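# Endpoint local smoothing for averages over curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beltran and Hickman showed that local smoothing of order $\sigma$ for averages over a nondegenerate curve in $\mathbb R^n$ requires $\sigma\le\sigma(p,n)$. Gan, Maldague and Oh showed that $\sigma<\sigma(p,n)$ suffices. We prove that the estimate with $\sigma=\sigma(p,n)$ fails for $2<p\le4$ and holds for $4<p<\infty$, $p\ne4(n-1)$. We also prove the endpoint local smoothing estimate for the wave equation in $2+1$ dimensions for all $p>4$.

## 1. Introduction

Let $n\ge2$, let $\gamma$ be a smooth curve in $\mathbb R^n$ with $\det(\gamma',\dots,\gamma^{(n)})\neq0$, and let $\chi\ge0$ be a nonzero smooth bump function. Put $A_tf(x)=\int f(x-t\gamma(s))\chi(s)\,ds$. For $2\le p<\infty$ consider
$$\Big(\int_1^2\|A_tf\|_{L^p_\sigma(\mathbb R^n)}^p\,dt\Big)^{1/p}\lesssim\|f\|_p,\tag{1.1}$$
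and let
$$\sigma(p,n)=\min\Big\{\frac1n,\ \frac1n\Big(\frac12+\frac2p\Big),\ \frac2p\Big\}.$$
The three terms are active on $[2,4]$, $[4,4(n-1)]$ and $[4(n-1),\infty)$ respectively.

**Previous results.** Ko, Lee and Oh [KLO] proved (1.1) for $\sigma<2/p$ and $p>4n-2$. Beltran and Hickman [BH] proved that $\sigma\le\sigma(p,n)$ is necessary. Gan, Maldague and Oh [GMO] then proved (1.1) for all $\sigma<\sigma(p,n)$; the case $n=2$ is due to Guth, Wang and Zhang [GWZ]. The related maximal conjecture was settled by Gan, Oh and Shin [GOS].

At $\sigma=\sigma(p,n)$, the estimate holds for $p=2$ by Plancherel's theorem. It is known to fail for $n=2$ and $2<p\le4$; see [W]. To my knowledge no other case was decided. For the wave equation in $\mathbb R^d$, Heo, Nazarov and Seeger [HNS] proved endpoint estimates for $d\ge4$ and $p>2(d-1)/(d-3)$. The theorems for $d=2$ [GWZ] and $d=3$ [O] lose $\varepsilon$ derivatives.

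**Theorem 1.** *Let $n\ge2$ and $\sigma=\sigma(p,n)$.*

*(a) If $2<p\le4$, then (1.1) is false.*

*(b) If $4<p<\infty$ and $p\ne4(n-1)$, then (1.1) is true.*

Thus the Beltran–Hickman condition improves to a strict inequality in range (a), and it is necessary and sufficient in range (b). For $n=2$ the classification is complete. For $n\geq3$ we do not decide the single pair $p=4(n-1)$, $\sigma=2/p$.

**Theorem 2.** *For $4<p<\infty$,*
$$\|e^{it\sqrt{-\Delta}}f\|_{L^p(\mathbb R^2\times[1,2])}\lesssim\|f\|_{L^p_{1/2-2/p}(\mathbb R^2)}.$$

There are two main new tools: a reverse square function estimate without $\varepsilon$-loss (§4), and a power-saving bound for tangencies (§5). The only deep results we quote are Theorems A and B in §3. In particular we do not use the theorem of [GMO].

Several ideas are borrowed. Section 2 adapts Fefferman's Besicovitch set argument [F], as in [W]. Lemma 3.2 and the use of thin slices of a cone follow [GWZ]. Lemma 5.1 is a high–low argument in the style of [GSW, GGW]. The decomposition by type in §7 follows [PS, BGHS, KLO], and the sharp function argument in §8 is modelled on [PRS].

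## 2. Proof of Theorem 1(a)

Suppose that (1.1) holds with $\sigma=1/n$ and $p>2$. Fix an interval $J$ on which $\chi\gtrsim1$, and finitely many points $s_\nu\in J$. Let $\xi_\nu$ be a unit vector orthogonal to $\gamma'(s_\nu),\dots,\gamma^{(n-1)}(s_\nu)$, and put $Q_\nu=\langle\gamma,\xi_\nu\rangle$. Let $g_\nu\ge0$ be Schwartz functions with compact Fourier support.

Apply (1.1) to $\sum\pm e^{i\lambda x\cdot\xi_\nu}g_\nu$. For large $\lambda$, Khintchine's inequality gives
$$\Big\|\Big(\sum|I_\nu|^2\Big)^{1/2}\Big\|_{L^p(\mathbb R^n\times[1,2])}\lesssim\Big\|\Big(\sum g_\nu^2\Big)^{1/2}\Big\|_p,$$
where
$$I_\nu=\lambda^{1/n}\int e^{-i\lambda t(Q_\nu(s)-Q_\nu(s_\nu))}g_\nu(x-t\gamma(s))\chi(s)\,ds.$$
By stationary phase, locally uniformly as $\lambda\to\infty$,
$$I_\nu=\sum_sc_s\,t^{-1/n}e^{-i\lambda t(Q_\nu(s)-Q_\nu(s_\nu))}\chi(s)g_\nu(x-t\gamma(s))+o(1).$$
The sum runs over the finitely many zeros of $Q_\nu'$ of order $n-1$, which include $s_\nu$. The constants $c_s=\int\exp(-iQ_\nu^{(n)}(s)y^n/n!)\,dy$ satisfy $\operatorname{Re}c_s\gtrsim1$.

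Terms with $Q_\nu(s)\ne Q_\nu(s_\nu)$ tend weakly to zero. So the weak limit of $I_\nu$ has real part $\gtrsim g_\nu(x-t\gamma(s_\nu))$. By lower semicontinuity and density, for all $G_\nu\ge0$,
$$\Big\|\sum G_\nu(x-t\gamma(s_\nu))\Big\|_{L^{p/2}(\mathbb R^n\times[1,2])}\lesssim\Big\|\sum G_\nu\Big\|_{p/2}.\tag{2.1}$$

The first coordinate $\gamma_1$ is not constant on $J$. Hence a suitable affine image of a Besicovitch set is a compact null set that contains, for each $y$ in some interval $Y$, a segment $\{(v(y)+yT,T):\frac12\le T\le1\}$ with $v(y)\in\gamma_1(J)$. The map $(X,T)\mapsto(X/T,1/T)$ sends it to a compact null set $\mathcal K$ containing the segments $\{(y+tv(y),t):1\le t\le2\}$.

Divide $Y$ into $N$ equal intervals $Y_\nu$ and pick $y_\nu\in Y_\nu$. Choose $s_\nu$ with $\gamma_1(s_\nu)=v(y_\nu)$, and let $G_\nu(x)=1_{Y_\nu}(x_1)1_{|x'|\le1}$. The right side of (2.1) is independent of $N$. The function on the left has integral $\sim1$. It is supported where $|x'|\lesssim1$ and $\operatorname{dist}((x_1,t),\mathcal K)\lesssim1/N$, a set of measure $o(1)$. Since $p/2>1$, this contradicts Hölder's inequality. ∎

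## 3. Tools

### Conventions

Curves are now defined on $[-3,3]$. Constants are uniform over uniformly nondegenerate families of curves that are bounded in $C^\infty$, and over bounded families of cutoffs. The numbers $\varepsilon,N>0$ are arbitrary, and $c>0$ may change from line to line. The *spectrum* of a function is its Fourier support. We write $\varphi$ for a smooth cutoff that equals $1$ on the unit ball $B_1$ and is supported in $2B_1$.

Write $z=(x,t)$, $\zeta=(\xi,\xi_0)$, $\Gamma=(\gamma,1)$ and
$$P(s)=P_\zeta(s)=\langle\Gamma(s),\zeta\rangle.$$
Then $\sum_{j=0}^n|P^{(j)}(s)|\sim|\zeta|$, and $P'$ has $O(1)$ zeros if $\xi\ne0$.

The letters $\theta,\tau$ denote dyadic subintervals of $[0,1]$. For $\tau=[s_\tau,s_\tau+\ell]$ put
$$L_\tau=\big(\ell\gamma'(s_\tau),\dots,\ell^n\gamma^{(n)}(s_\tau)\big),\qquad\mathcal L_\tau(x,t)=(L_\tau x+t\gamma(s_\tau),t),\qquad X_\tau=L_\tau B_1.$$
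*Rescaling $\tau$* means composing with $\mathcal L_\tau$. It replaces $\gamma$ by $L_\tau^{-1}(\gamma(s_\tau+\ell\,\cdot)-\gamma(s_\tau))$ and $P$ by $P(s_\tau+\ell\,\cdot)$. The rescaled curves form a uniform family that is closed under further rescaling. The new frequency has length
$$|\zeta|_\tau:=|\mathcal L_\tau^T\zeta|\sim\max_{0\le j\le n}\ell^j|P^{(j)}(s_\tau)|.$$

Fix weights $w\sim\langle x\rangle^{-10n}$ on $\mathbb R^n$ and $\tilde w\sim\langle t\rangle^{-10n}$ on $\mathbb R$, each with spectrum in the unit ball. Put $\omega=w\otimes\tilde w$, $w_b=b^nw(b\,\cdot)$, $\omega_b=b^{n+1}\omega(b\,\cdot)$ and $w^\tau=|\det L_\tau|^{-1}w\circ L_\tau^{-1}$. For a symmetric convex body $X$, let $X^*$ be its polar and let $\mathrm{Av}_XH=H*|X|^{-1}1_X$.

We use two standard facts. First, if $F$ has spectrum in $\{|\zeta|\lesssim1/r\}$ and every $r$-ball contains at most $M$ points of $E\subset\mathbb R^{n+1}$, then
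$$\sum_{z\in E}|F(z)|^q\lesssim Mr^{-n-1}\|F\|_q^q.\tag{3.1}$$
Second, let $m:\mathbb R^n\to\ell^2$ be supported in $\{|\xi|\lesssim1\}$, with $\|\partial_{v_1}\cdots\partial_{v_j}m\|_{\ell^2}\lesssim_j1$ for all $j\ge0$ and $v_i\in X^*\cap B_1$. Then
$$\mathrm{Av}_X\|m(D)f\|_{\ell^2}^2\lesssim\|f\|_\infty^2.\tag{3.2}$$
Indeed, local constancy lets us replace $X$ by $X+B_1$. After a linear change of variables, (3.2) follows from the boundedness of $m(D)$ on $L^2(\langle x\rangle^{-n-1})$.

### Quoted results

**Theorem A** (decoupling; [BDG], in the conical form of [BGHS, §§4, 7]). *Let $2\le m\le n$, $2\le q<\infty$ and $e_m=\min\{q/2,m(m+1)/2\}$. For $|\theta|=\delta$ let $G_\theta$ have spectrum in*
$$\{|\zeta|\le B,\quad|P^{(m)}(s_\theta)|\ge1/B,\quad|P^{(j)}(s_\theta)|\le B\delta^{m-j}\text{ for }0\le j<m\}.$$
*Then $\|\delta\sum G_\theta\|_q^q\lesssim_{B,\varepsilon}\delta^{e_m-\varepsilon}\cdot\delta\sum\|G_\theta\|_q^q$.*

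**Theorem B** (Guth–Maldague [GM, Theorem 1]; the case $k=2$ is due to Córdoba and Fefferman, and $k=3$ to Maldague). *Let $\gamma_\circ(s)=(s,\dots,s^k)$ and $p_k=k(k+1)/2+1$. For $|\tau|=1/K$ let $F_\tau:\mathbb R^k\to\mathbb C$ have spectrum in*
$$\Big\{\gamma_\circ(s_\tau)+\sum_{j=1}^ky_j\gamma_\circ^{(j)}(s_\tau):|y_j|\le BK^{-j}\Big\}.$$
*Then $\|\sum F_\tau\|_p\lesssim_{B,\varepsilon}K^\varepsilon\|(\sum|F_\tau|^2)^{1/2}\|_p$ for $2\le p\le p_k$.*

In both statements a general $B$ reduces to a fixed one by finite decompositions and rescaling.

### Three lemmas

**Lemma 3.1.** *Let $b>0$, $M\ge1$ and $q\ge2$. For $|\tau|=\ell$ let $G_\tau$ have spectrum in $\{|\zeta|_\tau\le b,\ |L_\tau^T\xi|\ge b/M\}$. Then*
$$\Big\|\sum G_\tau\Big\|_q\lesssim M^{1/q}\ell^{-(1-2/q)}\Big(\sum\|G_\tau\|_q^q\Big)^{1/q}.$$

*Proof.* If $\zeta$ lies in the set belonging to $\tau$, then $|P|\lesssim b$ on $\tau$ and $\int_\tau|P'|\gtrsim b/M$. Since $P$ has $O(1)$ intervals of monotonicity, $\int_{\{|P|\lesssim b\}}|P'|\lesssim b$. So these sets overlap $O(M)$ times.

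The same holds for the supports of the multipliers $\varphi(\mathcal L_\tau^T\zeta/b)(1-\varphi(2ML_\tau^T\xi/b))$. These reproduce $G_\tau$ and are bounded on $L^\infty$. Now interpolate between $q=2$ and $q=\infty$. ∎

In particular Theorem A also holds for $m=1$.

**Lemma 3.2.** *Let $q\geq 2$, let $g_\theta\ge0$ for $|\theta|=\delta$, and put $W=\tilde w(t)\sum_\theta(g_\theta*w^\theta)(x-t\gamma(s_\theta))$. Then $W=\sum_\ell W_\ell$, summed over dyadic $\ell\in[\delta,1]$, where $W_\ell$ has spectrum in $\{|\xi|\gtrsim1/\ell\}$ if $\ell<1$, and*
$$\|W_\ell\|_q\lesssim\ell^{-(1-2/q)}\Big(\sum_{|\tau|=\ell}\Big\|\mathrm{Av}_{X_\tau}\sum_{\theta\subset\tau}g_\theta\Big\|_q^q\Big)^{1/q}.$$

*Proof.* Let $\widehat{\psi_\tau}=\varphi(L_\tau^T\xi)-\varphi(L_{\tau'}^T\xi)$, where $\tau'$ is the parent of $\tau$. For $\tau=[0,1]$ omit the second term. Then $w^\theta=\sum_{\tau\supseteq\theta}w^\theta*\psi_\tau$. Set $W_\ell=\sum_{|\tau|=\ell}G_\tau$, with
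$$G_\tau=\tilde w(t)\sum_{\theta\subset\tau}(g_\theta*w^\theta*\psi_\tau)(x-t\gamma(s_\theta)).$$
For $\ell<1$ we have $|\zeta|_\tau\sim|L_\tau^T\xi|\sim1$ on the spectrum of $G_\tau$. Since $X_\theta\subset CX_\tau$ and $\gamma(s_\theta)-\gamma(s_\tau)\in CX_\tau$,
$$|w^\theta*\psi_\tau|(x-t\gamma(s_\theta))\lesssim\langle t\rangle^{n+1}|\det L_\tau|^{-1}\langle L_\tau^{-1}(x-t\gamma(s_\tau))\rangle^{-n-1}.$$
Thus $\|G_\tau\|_q\lesssim\|\mathrm{Av}_{X_\tau}\sum_{\theta\subset\tau}g_\theta\|_q$. Apply Lemma 3.1. ∎

**Lemma 3.3.** *Let the functions $G_s$, $0\le s\le1$, have spectra in a common annulus $\{r\le|\zeta|\le4r\}$.*

*(i) Let $q=n(n+1)$ and $0<b_0\le b_1^2\le1$. If $|P(s)|\le b_0|\zeta|$ and $|P'(s)|\le b_1|\zeta|$ on the spectrum of $G_s$, then*
$$\Big\|\int G_s\,ds\Big\|_q^q\lesssim b_0^{1-\varepsilon}b_1\int\|G_s\|_q^q\,ds.$$

*(ii) Let $2\le q<\infty$ and $0<b_0\le1$. If $|P(s)|+b_0|P'(s)|\le B\max_{2\le j\le n}b_0^j|P^{(j)}(s)|$ on the spectrum of $G_s$, then the same inequality holds with the factor $b_0^{\min(q/2,3)-\varepsilon}$.*

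*Proof.* Dilate so that $r=1$. We choose dyadic constants $1\gg\delta_n\gg\dots\gg\delta_1\gg\delta_0$ in this order. Constants $C_m$ may depend on $\delta_{m+1},\dots,\delta_n$ but not on $\delta_m$. For $b_0\ge\delta_0$ the claims follow from Minkowski's inequality, so let $b_0<\delta_0$.

Put $\psi_m=\prod_{j<m}\varphi(\delta_m^{-m}P^{(j)}(s))$. Then $\psi_1=1$ on the spectrum of $G_s$. So $G_s=\sum_{m=1}^nG_s^m$, where $G^m_s$ is obtained by applying the multiplier $\psi_m\prod_{i>m}(1-\psi_i)$. We have $\|G_s^m\|_q\lesssim\|G_s\|_q$. On the spectrum of $G^m_s$ we have $|P^{(j)}(s)|\le2\delta_m^m$ for $j<m$, and $|P^{(m)}(s)|\ge1/C_m$.

Theorem A therefore applies to the averages of $G^m_s$ over intervals $\theta$ of length $\delta_m$, and gives a factor $C_m\delta_m^{e_m-\varepsilon/2}$. On the spectra of these averages, $|\zeta|_\theta$ is within a factor $C_m$ of $\delta_m^m$. Rescale $\theta$ and split into $C_m$ annuli. The hypotheses then hold again, with new parameters.

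In case (i) these are
$$b_0'=C_mb_0\delta_m^{-m},\qquad b_1'=\min(1,C_mb_1\delta_m^{1-m}).$$
We have $b_0'\le b_1'^2$. This is clear for $m\ge2$. For $m=1$, nonvanishing of $G^1_s$ forces $b_1\ge1/C_1$, so $b_1'=1$. Also $e_m=m(m+1)/2\ge2m-1$.

In case (ii) we have $G_s^1=0$ and $b_0'=b_0/\delta_m$. Also $e_m\ge\min(q/2,3)$ for $m\ge2$.

Let $\mathcal K<\infty$ be the best implicit constant over all $b_0\ge\beta$, for a fixed $\beta>0$. In both cases the $m$-th part obeys the claimed inequality with constant $C_m\delta_m^{\varepsilon/2}\mathcal K$. If the $\delta_m$ are small enough, the sum of the parts obeys it with constant $\mathcal K/2$. Hence $\mathcal K$ is bounded independently of $\beta$. ∎

## 4. A reverse square function estimate without loss

**Lemma 4.1.** *In the setting of Theorem B, let $2<p<\infty$, $\beta=(1-p_k/p)_+$ and $\vartheta=(p-p_k)_+/(p-2)$. Then*
$$\Big\|\sum F_\tau\Big\|_p\lesssim K^{\beta+\varepsilon}\Big\|\Big(\sum|F_\tau|^2\Big)^{1/2}\Big\|_p^{1-\vartheta}\Big(\sum\|F_\tau\|_p^p\Big)^{\vartheta/p}.$$

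*Proof.* Let $p>p_k$. It suffices to bound the left side on one ball of radius $K^k$. The general case follows by multiplying by band-limited cutoffs and summing with Hölder's inequality. Normalise $\sum\|F_\tau\|_p^p=1$, and let $S$ be the square function.

For each $\tau$ take a nonnegative band-limited partition of unity $\{\psi_T\}$ adapted to a tiling by the dual box. The numbers $h_T=\|\psi_T^{1/2}F_\tau\|_\infty$ satisfy $\sum_Th_T^p|T|\lesssim\|F_\tau\|_p^p$. For dyadic $h\lesssim1$ put $F_\tau^h=\sum_{h<h_T\le2h}\psi_TF_\tau$. Then
$$|F_\tau^h|\le|F_\tau|,\qquad|F_\tau^h|\lesssim h,\qquad\sum_\tau\|F_\tau^h\|_2^2\lesssim h^{2-p}.$$
Since $p_k=(1-\vartheta)p+2\vartheta$, Theorem B and Hölder's inequality give
$$\int\Big|\sum_\tau F^h_\tau\Big|^p\lesssim(Kh)^{p-p_k}K^\varepsilon\|S\|_p^{(1-\vartheta)p}h^{(2-p)\vartheta}=K^{p-p_k+\varepsilon}\|S\|_p^{(1-\vartheta)p}.$$
The values $h\le K^{-C}$ contribute $O(1)$ on the ball, which is acceptable because $\|S\|_p\ge1$. There are $O(\log K)$ other values. ∎

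Fix $2\le k\le n$. For $|\theta|=\delta$ let $F_\theta:\mathbb R^{n+1}\to\mathbb C$ have spectrum in the set where
$$|\zeta|\le B,\qquad|P^{(j)}(s_\theta)|\le B\delta^{k-j}\ \ (0\le j<k),\qquad|P^{(k)}|\ge1/B\text{ on }[0,1].\tag{4.1}$$
Put $F_\tau=\sum_{\theta\subset\tau}F_\theta$ and $S_\tau=(\sum_{\theta\subset\tau}|F_\theta|^2)^{1/2}$. We omit the subscript when $\tau=[0,1]$. Define
$$\mathcal N=\Big(\sum_{|\tau|\ge\delta}|\tau|^{-\nu p}\|S_\tau\|_p^p\Big)^{1/p}.$$

**Proposition 4.2.** *There is $c_k>0$ such that the following holds. Assume either that $k=2$, $p=4$ and $\nu>0$, or that $k\ge3$, $4<p<4(k-1)+c_k$ and $\nu<\frac12-\frac2p$ is sufficiently close to $\frac12-\frac2p$. Then, uniformly in $\delta$,*
$$\|F\|_p\lesssim\mathcal N.$$
*Moreover there are real functions $\mathcal B_\ell$, for dyadic $\ell\in[\delta,1]$, with spectrum in $\{|\zeta|\gtrsim\ell\}$, such that*
$$|F|^2\le CS^2+\sum_\ell\mathcal B_\ell,\qquad\|\mathcal B_\ell\|_{p/2}\lesssim\ell^{c}\mathcal N^2.\tag{4.2}$$

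The case $k=n=2$ is the theorem of [GWZ].

*Proof. Step 1: off-diagonal terms.* Call two intervals of length $\ell$ *close* if their left endpoints differ by at most $C_1\ell$. Write $\tau\sim\tau'$ if they are not close but their parents are. Put
$$\mathcal B_\ell=\sum_{\tau\sim\tau',\,|\tau|=\ell}F_\tau\overline{F_{\tau'}}.$$
Expanding $|F|^2$ gives the pointwise inequality in (4.2).

Let $\zeta,\zeta'$ lie in the spectra of $F_\tau,F_{\tau'}$, and let $s\in\tau$. Then $|P^{(k-1)}_\zeta(s)|\le C\ell$, while $|P_{\zeta'}^{(k-1)}(s)|\ge(C_1/B-C)\ell$. For large $C_1$ it follows that
$$|P^{(k-1)}_{\zeta-\zeta'}(s)|\ge\ell,\qquad|\zeta-\zeta'|_\tau\lesssim\ell^k,\qquad\ell\lesssim|\zeta-\zeta'|\lesssim1.$$
If $k\ge3$, apply Lemma 3.3(ii) with $b_0=\ell$ on $O(\log(2/\ell))$ annuli. If $k=2$, apply Lemma 3.1. With $e=\min(p/4,3)$ we get
$$\|\mathcal B_\ell\|_{p/2}\lesssim\ell^{-1+2(1+e)/p-\varepsilon}\Big(\sum_{|\tau|=\ell}\|F_\tau\|_p^p\Big)^{2/p}.\tag{4.3}$$
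This remains true if some of the pairs are omitted.

*Step 2: thin slices.* Let $K$ be a large dyadic constant. If $\delta\gtrsim_K1$, the Cauchy–Schwarz inequality suffices. Otherwise cut $[0,1]$ and the ball $\{|\zeta|\le B\}$ into $O_K(1)$ small pieces. The frequency cutoffs do not depend on $\theta$, so they increase $\mathcal N$ by a factor $O_K(1)$. After rescaling and a scalar dilation, we may assume that
$$|P^{(k)}-1|\le K^{-k}\text{ on }[0,1],\tag{4.4}$$
and that (4.1) holds with a constant independent of $K$.

Condition (4.4) and the middle condition in (4.1) imply $|\zeta|\lesssim1$. Both are invariant under $P\mapsto\ell^{-k}P(s_\tau+\ell\,\cdot)$, $\delta\mapsto\delta/\ell$. Let $\mathcal D<\infty$ be the best constant in $\|F\|_p\le\mathcal D\mathcal N$ for this class, with $\delta$ bounded below by an arbitrary positive number. Rescaling gives
$$\Big(\sum_{|\tau|=\ell}\|F_\tau\|_p^p\Big)^{1/p}\le\ell^\nu\mathcal D\mathcal N.$$
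Fix $0<c<\nu-\frac12+\frac{1+e}p$. By (4.3), $\|\mathcal B_\ell\|_{p/2}\lesssim\ell^{2c}\mathcal D^2\mathcal N^2$. In the expansion of $\sum_{|\tau|=1/K}|F_\tau|^2$ only scales $\ell<1/K$ occur. Hence
$$\Big\|\Big(\sum_{|\tau|=1/K}|F_\tau|^2\Big)^{1/2}\Big\|_p\lesssim(1+K^{-c}\mathcal D)\mathcal N,$$
with a constant independent of $K$.

*Step 3: closing the induction.* We may assume $\delta\le K^{-k}$. On the spectrum of $F_\theta$, Taylor's formula and (4.4) give
$$P^{(k-j)}(0)=(-s_\theta)^j/j!+O(K^{-k}),\qquad1\le j\le k.$$
So Lemma 4.1 applies in these $k$ linear coordinates. Integrating in the remaining variables, we obtain
$$\mathcal D\le C_K+CK^{\beta+\varepsilon}(1+K^{-c}\mathcal D)^{1-\vartheta}(K^{-\nu}\mathcal D)^\vartheta.$$
Since $\vartheta<1$, this bounds $\mathcal D$ for large $K$, provided that
$$\beta<(1-\vartheta)c+\vartheta\nu.\tag{4.5}$$

This is automatic when $p\le p_k$. For $p\le4(k-1)$ the remaining cases are $k=3$, $7<p\le8$ and $k=4$, $11<p\le12$. There the limiting values $\nu=\frac12-\frac2p$ and $c=\frac14-\frac1p$ satisfy $\beta\le c<\nu$, and $\vartheta>0$. So (4.5) holds. By continuity it also holds for slightly smaller $\nu,c$, and for $p$ slightly above $4(k-1)$.

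Finally, apply the bound $\|F\|_p\lesssim\mathcal N$ to each rescaled $F_\tau$ in (4.3). This gives (4.2). ∎

## 5. Tangencies

For $1\le r\le R$ define the plank
$$T_s(r,R)=\{t\Gamma(s)+v\Gamma'(s)+y:\ |t|\le R,\ |v|\le\sqrt{rR},\ |y|\le r\}.$$
Planks whose parameters $s$ differ by $O(\sqrt{r/R})$ are comparable. In this section $q=n(n+1)$, and $E\subset\mathbb R^{n+1}$ is finite.

**Lemma 5.1.** *Let $E'\subset E$. Suppose that for $r\le\varrho\le R$, every $\varrho$-ball contains at most $M(\varrho/r)^{n-1}\max(1,\varrho/\sqrt{rR})$ points of $E'$. Then for $\Theta\geq1$,*
$$\sum_{z\in E'}\big|\{s\in[0,1]:\#(E\cap(z+T_s(r,R)))>\Theta M\}\big|\lesssim R^\varepsilon\Theta^{-1/q}\#E.$$

*Proof.* By scaling take $r=1$, and write $T_s=T_s(1,R)$. Let
$$Y_s=\{z\in\mathbb R^{n+1}:\#(E\cap(z+T_s))>\Theta M\}.$$
Chebyshev's inequality gives $|Y_s+T_s|\lesssim R^{3/2}\#E/(\Theta M)$.

Choose $\eta_s\ge|T_s|^{-1}1_{T_s}$ with $\|\eta_s\|_1\lesssim1$ and spectrum in $T_s^*$. Put $G_s=1_{Y_s+T_s}*\eta_s$, so that $G_s\ge1_{Y_s}$. Decompose $\int G_s\,ds=\sum_\varrho G^\varrho$ over dyadic $1\le\varrho\le R$, where $G^\varrho$ has frequency $\sim1/\varrho$. The last piece contains all frequencies $\lesssim1/R$.

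On $T_s^*$ we have $|P(s)|\le1/R$ and $|P'(s)|\le R^{-1/2}$. So Lemma 3.3(i) gives
$$\|G^\varrho\|_q^q\lesssim R^\varepsilon\,\frac\varrho R\,\min(1,\varrho R^{-1/2})\,\frac{R^{3/2}\#E}{\Theta M}.$$
For the last piece this is just Minkowski's inequality. By (3.1), $\sum_{z\in E'}|G^\varrho(z)|^q\lesssim R^\varepsilon\#E/\Theta$. Apply Hölder's inequality and sum in $\varrho$. ∎

**Proposition 5.2.** *There is $c=c(n)>0$ such that the following holds for all small $\kappa>0$ and large $R$. Let $D=R^\kappa$, and suppose that $\#(E\cap B(z,r))\le Dr^{n-1}$ for all $z$ and $1\le r\le R$. Then there are sets $B_z\subset[0,1]$, for $z\in E$, with*
$$\sum_{z\in E}|B_z|\lesssim R^{-c}\#E,$$
*such that $s\in B_z\cup B_{z'}$ whenever $s\in[0,1]$, $z,z'\in E$, $|z-z'|\ge R/D$ and $z'-z\in DT_s(1,R)$.*

*Proof.* Let $a,a'$ range over the numbers in $[0,1]$ for which $R^a,R^{a'}$ are powers of $2$. Define $g_z$, $h_z$ and $d$ by
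$$\#(E\cap B(z,R^a))=R^{(n-1)a+g_z(a)},$$
$$h_z(a)=\max_{a'\ge a}\Big[g_z(a')-\Big(a'-\frac{1+a}2\Big)_+\Big],\qquad d(a)=\frac{\min(a,1-a)}2.$$
Then $-(n-1)a\le g_z(a)\le h_z(a)\le\kappa$. Put $c_0=1/(32n)$. Write $z\prec_az'$ if
$$g_{z'}(a)+d(a)\ge h_z(a)+c_0.$$

*Claim: for any $z,z'\in E$ there is $a$ with $z\prec_az'$ or $z'\prec_az$.* Suppose not. Then $g=\max(g_z,g_{z'})$ and $h=\max(h_z,h_{z'})$ satisfy $g+d<h+c_0\le\kappa+c_0$ everywhere. For $a\le\frac14\le a'$ this gives
$$g(a')-\Big(a'-\frac{1+a}2\Big)_+\le\kappa+c_0-d(a')-\Big(a'-\frac58\Big)_+\le-\frac1{16}.$$
Let $a$ maximise $g$ on $[2c_0,\frac14]$. Then $g(a)\ge-2(n-1)c_0-o(1)>-\frac1{16}$, so $h(a)=g(a)$. But $d(a)\ge c_0$, a contradiction.

Call $z'$ a *partner of $z$ in direction $s$* if $z\prec_az'$, $|z-z'|\ge R/D$ and $z'-z\in DT_s(1,R)$. Let $B_z^a$ be the set of directions in which $z$ has a partner, and put $B_z=\bigcup_aB_z^a$. By the claim, it remains only to bound $\sum_z|B_z^a|$.

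Fix $a$, and put $r=R^a$ and $M_z=r^{n-1}R^{h_z(a)}$. Divide $[0,1]$ into intervals $J$ of length $\sim\sqrt{r/R}$. Call $(z,J)$ *heavy* if
$$\#\big(E\cap(z+CDT_s(r,R))\big)>D^CR^{c_0/2}M_z\quad\text{for all }s\in J.$$
Sort the points $z$ into $O(\log R)$ classes by the dyadic size of $M_z$. By the definition of $h_z$, each class satisfies the hypothesis of Lemma 5.1 at the scales $(CDr,CDR)$, with $M\sim D^{O(1)}M_z$. Therefore
$$\sum_{(z,J)\text{ heavy}}|J|\lesssim R^{\varepsilon-c_0/(2q)}\#E.$$

Suppose that $(z,J)$ is not heavy, and let $z'$ be a partner of $z$ with direction in $J$. The ball $B(z',r)$ lies in $z+CDT_s(r,R)$ for every $s\in J$. It contains at least $M_zR^{c_0-d(a)}$ points of $E$. Hence all these partners are covered by $D^CR^{d(a)-c_0/2}$ balls of radius $3r$.

If $z'-z=(x,t)$ has direction $s$, then $|t|\gtrsim R/D$ and $\gamma(s)=x/t+O(D^2R^{-1/2})$. So the partners in one ball account for a set of directions of measure $\lesssim D^2\max(R^{-1/2},r/R)$. Since
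$$R^{d(a)}\max(R^{-1/2},r/R)=\sqrt{r/R},$$
we get $|B_z^a\cap J|\lesssim D^{C+2}R^{-c_0/2}|J|$. For small $\kappa$ the proposition follows with $c=c_0/(4q)$. ∎

## 6. The endpoint at nondegenerate frequencies

Let $\mathcal O\subset\{|\xi|\sim1\}$ be a ball. Assume for $\xi\in\mathcal O$ that $|P''|\gtrsim1$ on $[-3,3]$ and that $P'$ has a zero $\mathfrak s(\xi)\in[0,1]$. Put $\phi(\xi)=\langle\gamma(\mathfrak s(\xi)),\xi\rangle$ and $U_t=e^{-it\phi(D)}$. For $a\in C_c^\infty(\mathcal O)$ and $R\ge1$, let
$$u_0=R^{-1/2}a(D)f,\qquad u(\cdot,t)=U_tu_0.$$

**Proposition 6.1.** *For $4<p<\infty$ we have $\int_0^R\|u(t)\|_p^p\,dt\lesssim R^{-1}\|f\|_p^p$.*

We may take $R$, and all scales $r$ below, to be powers of $4$. By Marcinkiewicz interpolation it suffices to treat $|f|\le1_\Omega$, with $|\Omega|$ in place of $\|f\|_p^p$.

### Wave packets

We have $\partial_v\phi=\langle\gamma(\mathfrak s),v\rangle$ and $\partial_v\mathfrak s=-\langle\gamma'(\mathfrak s),v\rangle/P''(\mathfrak s)$. So if $|v_i|\le1$ and $|\langle\gamma'(\mathfrak s),v_i\rangle|\lesssim\beta\le 1$, then by induction
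$$|\partial_{v_1}\cdots\partial_{v_j}\mathfrak s|\lesssim\beta\quad(j\ge1),\qquad|\partial_{v_1}\cdots\partial_{v_j}\phi|\lesssim\beta^2\quad(j\ge2).\tag{6.1}$$

At a scale $1\le r\le R$, let $J$ run over the dyadic intervals of length $r^{-1/2}$. Put $h_J=\tilde a\cdot\varphi_J\circ\mathfrak s$. Here $\varphi_J$ is a real bump function adapted to $3J$, with $\sum\varphi_J^2=1$ on $[0,1]$, and $\tilde a\in C_c^\infty(\mathcal O)$ takes values in $[0,1]$ and equals $1$ on $\operatorname{supp}a$. Let $u_J=h_J(D)u$.

Let $\|\cdot\|_J$ be the norm on $\mathbb R^n$ with unit ball
$$Z_J=\{v\gamma'(s_J)+y:|v|\le r^{1/2},\ |y|\le1\}.$$
Integrate by parts, using (6.1) with $\beta=|J|$. For any $s\in7J$, this bounds the kernel of $U_th_J(D)$ by
$$C_N\langle t/r\rangle^N|J|\,\big(1+\|x-t\gamma(s)\|_J\big)^{-N}.\tag{6.2}$$
The same holds for any other bump function adapted to $3J$.

Now let $\psi_I$ be a bump function adapted to an interval $I$ with $|I|\ge R^{-1/2}$. Splitting it at the scale $r=R$ gives
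$$\|\psi_I(\mathfrak s(D))u(t)\|_\infty\lesssim|I|,\qquad|t|\le2R.\tag{6.3}$$
In particular $|u|\lesssim1$ and $|u_J|\lesssim|J|$.

**Lemma 6.2.** *Let $|\tau|=\ell\ge r^{-1/2}$, $X=rX_\tau+B_1$ and $|t|\le2R$. Then $\mathrm{Av}_X\sum_{J\subset\tau}|u_J(t)|^2\lesssim1/r$.*

*Proof.* For $v_i\in X^*$, the bounds (6.1) hold with $\beta=1/(r\ell)\le|J|$. Split $u_J=\sum_Iu_{J,I}$ by a partition of unity $\psi_I(\mathfrak s(\xi))$, where $|I|=\max(\beta,1/(R\beta))\le\ell$.

Adding a small multiple of $X^*$ to $\xi$ changes $\mathfrak s$ by $O(\beta)$. So for fixed $J$ the pieces $u_{J,I}$ stay almost orthogonal after multiplication by a band-limited cutoff adapted to a translate of $X$. There are $O(\ell/|I|)$ intervals $I$. It therefore suffices to show
$$\mathrm{Av}_X\sum_J|u_{J,I}|^2\lesssim\beta|I|.$$
If $|I|=\beta$, this follows from (6.3). Otherwise $R\beta|I|=1$ and $R\beta^2\le1$. Then (3.2) applies to the multipliers $e^{-it(\phi(\xi)-\langle\gamma(s_I),\xi\rangle)}a\,h_J\,\psi_I(\mathfrak s)$, indexed by $J$. It gives the bound $1/R=\beta|I|$. ∎

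**Lemma 6.3.** *Let $|t_0|\le2R$, let the sets $Y_J\subset\mathbb R^n$ be measurable, and put*
$$v(t)=\sum_JU_{t-t_0}h_J(D)[1_{Y_J}u_J(t_0)].$$
*If $E$ is a $1$-separated subset of $\{|t-t_0|\le r\}$, then*
$$\sum_{z\in E}|v(z)|^4\lesssim r^\varepsilon\sum_J\int_{Y_J}|u_J(t_0)|^2.$$

*Proof.* Translate $t_0$ to $0$. Multiply the $J$-th term of $v$ by $\eta(t/r)$, where $\eta$ is a band-limited Schwartz function with $|\eta|\ge1$ on $[-1,1]$. The resulting functions $F_J$ satisfy (4.1) with $k=2$. By (3.1) and Proposition 4.2, $\sum_E|v|^4\lesssim r^\varepsilon\|S\|_4^4$.

Put $k_J=|J|(1+\|x\|_J)^{-2n-1}$ and $g_J=k_J*(1_{Y_J}|u_J(t_0)|^2)$. By (6.2),
$$|F_J|^2\lesssim\tilde w(t/r)\,g_J(x-t\gamma(s_J)).$$
Since $rX_J\subset CZ_J$, we have $g_J\lesssim\mathrm{Av}_{rX_J}g_J$. So Lemma 3.2, with $q=2$ and dilated by $r$, gives
$$\|S\|_4^4\lesssim r^{1+\varepsilon}\max_\ell\sum_{|\tau|=\ell}\Big\|\mathrm{Av}_{rX_\tau}\sum_{J\subset\tau}g_J\Big\|_2^2.$$

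Let $X$ be as in Lemma 6.2. For $J\subset\tau$ we have $B_1\subset Z_J\subset CX$, and hence
$$\mathrm{Av}_{rX_\tau}k_J\lesssim|X|^{-1}\sum_{i\ge0}2^{-i(n+1)}1_{C2^iX}.$$
Lemma 6.2 now gives $\mathrm{Av}_{rX_\tau}\sum_{J\subset\tau}g_J\lesssim1/r$. Therefore $\|S\|_4^4\lesssim r^\varepsilon\sum_J\|g_J\|_1$. ∎

### Proof of Proposition 6.1

Let $0<\alpha\lesssim1$, and let $E$ be a finite $1$-separated subset of $\{|u|>\alpha,\ 0\le t\le R\}$. It suffices to prove
$$\#E\lesssim\alpha^{-4-\varepsilon}|\Omega|/R.\tag{6.4}$$
Fix a small $\kappa=\kappa(n)$. Put $K_0=(A/\alpha)^{8/\kappa}$, where $A$ is large depending on $\varepsilon$. If $R\le K_0^2$, then (6.4) follows from Lemma 6.3 with $r=R$ and $Y_J=\mathbb R^n$. So assume $R>K_0^2$.

*Step 1: the energy passing through $E$.* Let $Q$ be a cube of side $r\le R$ that meets $E$, with centre $(x_Q,t_Q)$. For $z=(x_z,t_z)\in E\cap Q$ put
$$Y_{z,J}=x_z+(t_Q-t_z)\gamma(s_J)+r^\kappa Z_J,\qquad Y_{Q,J}=\bigcup_{z\in E\cap Q}Y_{z,J}.$$
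Define a contraction $V_Q:L^2\to\ell^2(L^2)$ and an energy $e(Q)$ by
$$V_Qg=\big(1_{Y_{Q,J}}h_J(D)U_{t_Q}g\big)_J,\qquad e(Q)=\|V_Qu_0\|^2.$$
By (6.2), $U_tV_Q^*V_Qu_0=u+O(r^{-N})$ on $E\cap Q$. So for $r\ge C/\alpha$, Lemma 6.3 gives
$$\alpha^4\#(E\cap Q)\lesssim r^\varepsilon e(Q).\tag{6.5}$$
Lemma 6.2 with $\ell=1$ gives $e(Q)\lesssim r^{n-1}$. Using the trivial bound for $r<C/\alpha$, we conclude that
$$\#(E\cap B(z,r))\lesssim\alpha^{-n-4}r^{n-1+\kappa},\qquad1\le r\le R.\tag{6.6}$$

*Step 2: the scales.* Let $r_0=R$, and let $r_{j+1}$ be the least power of $4$ that is at least $r_j^{1-\kappa}$. Stop at the first term $K\le K_0^2$. Then $K\ge K_0$.

Take nested grids of cubes with these side lengths. Call $z\in E$ a *boundary point* at scale $r=r_j$ if it lies within $r^{1-(n+2)\kappa}$ of the boundary of its cube. Under a random common translation of the grids this has probability $O(r^{-(n+2)\kappa})$. Since $\sum r_j^{-\kappa}\lesssim1$, we can fix the grids so that at every scale there are $O(r^{-(n+1)\kappa}\#E)$ boundary points.

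Let $e_j$ be the sum of $e(Q)$ over the cubes of side $r_j$. We shall prove
$$e_{j+1}\le e_j+Cr_{j+1}^{-\kappa}\#E.\tag{6.7}$$
It is essential that the coefficient of $e_j$ is $1$.

Granting (6.7), we finish as follows. Plancherel's theorem and bounded overlap give $e_0\lesssim\|u_0\|_2^2\lesssim|\Omega|/R$. Then (6.5) and (6.7) give
$$\alpha^4\#E\lesssim K^\varepsilon\big(|\Omega|/R+K^{-\kappa}\#E\big).$$
For $\varepsilon<\kappa/2$ and large $A$, the last term is absorbed by the left side. Since $K\le K_0^2$, this proves (6.4).

To prove (6.7), write $r'=r_j$ and $r=r_{j+1}$. Primes denote objects at scale $r'$.

*Step 3: comparing the two scales.* Let $Q\subset Q'$ and $v=V_{Q'}^*V_{Q'}u_0$. Then $\|v\|_2^2\le e(Q')$. We claim that
$$\|V_Q(u_0-v)\|=O(r^{-N}).\tag{6.8}$$
Indeed,
$$h_J(D)U_{t_Q}(u_0-v)=\sum_{J'}U_{t_Q-t_{Q'}}(h_Jh_{J'})(D)\big[1_{Y_{Q',J'}^c}u_{J'}(t_{Q'})\big].$$
If $h_Jh_{J'}\ne0$, then $Z_J\subset CZ_{J'}$. So for $y\in Y_{z,J}$, the point $y-(t_Q-t_{Q'})\gamma(s_{J'})$ lies within $\|\cdot\|_{J'}$-distance $O(r^\kappa)$ of the centre of $Y_{z,J'}$. Its distance to $Y^c_{Q',J'}$ is therefore at least $r'^\kappa/2$. Now (6.2) at scale $r'$ gives (6.8).

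*Step 4: discarding tangencies.* By (6.6), Proposition 5.2 applies at scale $r'$ with $D=r'^{(n+5)\kappa}$. Call $(z,J)$ *bad* if $z$ is a boundary point at scale $r$, or if $|B_z\cap7J|\ge|J|/2$. Otherwise call it *good*. Define $\tilde V_Q$ in the same way as $V_Q$, using only good pairs.

By (6.3), $\int_{Y_{z,J}}|u_J|^2\lesssim r^{n\kappa}|J|$. For small $\kappa$ it follows that
$$\sum_Q\big(e(Q)-\|\tilde V_Qu_0\|^2\big)\lesssim r^{n\kappa}\Big(r^{-(n+1)\kappa}\#E+\sum_z|B_z|\Big)\lesssim r^{-\kappa}\#E.\tag{6.9}$$

*Step 5: orthogonality.* Let $Q_1\ne Q_2$ be subcubes of $Q'$. Let $(z_i,J_i)$ be good pairs with $z_i\in Q_i$ and $h_{J_1}h_{J_2}\ne0$. Then $|z_1-z_2|\ge r'/D$, and there is some $s\in J_1\setminus(B_{z_1}\cup B_{z_2})$. Hence $z_1-z_2\notin DT_s(1,r')$.

Consequently, for $y_i\in Y_{z_i,J_i}$,
$$\|y_1-y_2-(t_{Q_1}-t_{Q_2})\gamma(s)\|_{J_1}\gtrsim D.$$
Since $|t_{Q_1}-t_{Q_2}|/r\le r'^\kappa$, the bound (6.2) gives $\|\tilde V_{Q_1}\tilde V_{Q_2}^*\|=O(r^{-N})$. Each $\tilde V_Q$ is a contraction, so by the $TT^*$ argument
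$$\sum_{Q\subset Q'}\|\tilde V_Qv\|^2\le(1+O(r^{-N}))\|v\|_2^2\le e(Q')+O(r^{-N}).$$
Sum over the at most $\#E$ cubes $Q'$, and use (6.8) and (6.9). This proves (6.7). ∎

## 7. Degenerate frequencies

Fix $\rho\in C_c^\infty((\frac12,3))$ equal to $1$ on $[1,2]$. Consider the operators from functions on $\mathbb R^n$ to functions on $\mathbb R^{n+1}$ given by
$$\widehat{T_\lambda f}(\zeta)=m(\zeta)\hat f(\xi),\qquad m(\zeta)=\int\hat\rho(P_\zeta(s))\,a(s,\zeta/\lambda)\,ds,$$
where $a$ is smooth and supported in $\{|s|\le2,\ |\zeta|\sim1\}$. We say that $T_\lambda$ has *type $k$* if $\sum_{j=0}^k|P^{(j)}_\zeta(s)|\gtrsim1$ on $\operatorname{supp}a$.

An operator is *negligible* if its norm is $O(\lambda^{-N})$ on every $L^p$. The part of $\rho(t)A_t$ at frequency $|\xi|\sim\lambda$ has type $n$, up to a negligible contribution from $|\xi_0|\gg\lambda$. Operators of type $1$ are negligible, because $\hat\rho$ has Schwartz antiderivatives of every order.

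A *pure* operator of type $k$ is an operator $\rho(t)A_t\,a(D/\lambda)$ with $\operatorname{supp}\chi\subset[\frac13,\frac23]$, such that $|P^{(k)}|\gtrsim1$ on $[-3,3]$ for all $\xi$ in a ball containing $\operatorname{supp}a$. Here $\chi$ need not be nonnegative. Use a partition of unity, a Fourier series in $s$, and a bounded affine change of variables. This writes every operator of type $k$, up to a negligible error, as a rapidly convergent sum of pure operators of types $2,\dots,k$, each followed by convolution with an $L^1$ kernel.

By van der Corput's lemma, $\|T_\lambda\|_{2\to2}\lesssim\lambda^{-1/k}$. Clearly $\|T_\lambda\|_{\infty\to\infty}\lesssim1$. The kernel of $T_\lambda$ is $O(\lambda^{-N}|z|^{-N})$ outside a fixed ball. Therefore
$$|T_\lambda f|^2*\omega\lesssim\lambda^{-2/k}\mathcal Mf,\qquad\mathcal Mf(x,t):=\tilde w(t)(|f|^2*w)(x).\tag{7.1}$$

From now on $q=p/2$.

**Proposition 7.1.** *Let $2\le k\le n$, $4<p<\infty$ and $p\ne4(k-1)$. If $T_\lambda$ has type $k$, then $\|T_\lambda f\|_p\lesssim\lambda^{-\sigma(p,k)}\|f\|_p$.*

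Consider first a pure operator of type $2$. After localising $a$, either $|P'|\gtrsim1$ on $\operatorname{supp}\chi$, or we are in the setting of §6. The first case is negligible. In the second, stationary phase writes the multiplier at time $t$ as $\lambda^{-1/2}e^{-it\phi(\xi)}a_\lambda(t,\xi/\lambda)$, with $a_\lambda$ bounded in $C_c^\infty$. So the case $k=2$ follows from Proposition 6.1 with $R\sim\lambda$.

The induction on $k$ needs two lemmas.

**Lemma 7.2.** *Suppose that Proposition 7.1 holds for $k$. If $T_\lambda$ has type $k$, $p>4(k-1)$ and $1\le\mu\le\lambda$, then*
$$\big\||T_\lambda f|^2*\omega_\mu\big\|_q\lesssim(\mu/\lambda)^c\lambda^{-4/p}\|f\|_p^2.$$

*Proof.* Without the factor $(\mu/\lambda)^c$ this holds for every $p>4(k-1)$. By interpolation it suffices to treat $p=\infty$. We may assume $|f|\le1$ and $\mu\ll\lambda$.

Write $T_\lambda f=\int G_s\,ds$, where $G_s=a(s,D/\lambda)[\rho(t)f(x-t\gamma(s))]$. Then $|G_s|+|\Gamma(s)\cdot\nabla G_s|\lesssim1$. Let $\eta$ be a band-limited cutoff adapted to a ball of radius $1/\mu$. For $|\zeta|\sim\lambda$ the sublevel set estimate gives
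$$\int(1+|P(s)|^2/\mu^2)^{-1}ds\lesssim(\mu/\lambda)^{1/n}.$$
By Plancherel's theorem and the Cauchy–Schwarz inequality,
$$\|\eta T_\lambda f\|_2^2\lesssim(\mu/\lambda)^{1/n}\int\big(\|\eta G_s\|_2^2+\mu^{-2}\|\Gamma(s)\cdot\nabla(\eta G_s)\|_2^2\big)ds\lesssim(\mu/\lambda)^{1/n}\mu^{-n-1}.\qquad∎$$

**Lemma 7.3.** *Let $v=T_\lambda f$ and $\lambda^\varepsilon\le b\le\lambda$. Then*
$$|v|^2*_xw_b\lesssim_\varepsilon|v|^2*\omega_b+\lambda^{-1}\mathcal Mf.$$

*Proof.* We first show that for each $\bar\xi$ there is a set $V$ of $O(1)$ real numbers such that
$$|m(\xi,\xi_0)|\le C_Nb^{-N}\quad\text{if }|\xi-\bar\xi|\le b\text{ and }\operatorname{dist}(-\xi_0,V)\ge Cb.\tag{7.2}$$
For $\bar\xi=0$ take $V=\{0\}$. Otherwise let $Q=\langle\gamma,\bar\xi\rangle$. Divide $[-2,2]$ into $O(1)$ intervals, on each of which $|Q^{(j)}|\sim|\bar\xi|$ for some $1\le j\le n$. Let $\mathcal Z$ consist of their endpoints and of the zeros of $Q',\dots,Q^{(j-1)}$ in each interval. Put $V=Q(\mathcal Z)$.

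For $s\notin\mathcal Z$ let $d=\operatorname{dist}(s,\mathcal Z)$, $g(y)=Q(s+dy)$ and $h=\max_{1\le i\le j}|g^{(i)}(0)|$. All derivatives of $g$ of positive order are $O(h)$ on $[-1,1]$. For $1\le i<j$ the function $g^{(i)}$ has no zero in $(-1,1)$, so Taylor's formula gives $|g^{(i+1)}(0)|^2\lesssim h|g^{(i)}(0)|$. It follows that $h\sim d|Q'(s)|$. Also $\operatorname{dist}(Q(s),V)\lesssim h$.

Now let $\zeta$ be as in (7.2). Inserting the factor $\varphi(P(s)/b)$ changes $m$ by $O(b^{-N})$. On the support of this factor $h\gg b$. Hence $d|P'|\sim h$ and $d^i|P^{(i)}|\lesssim_ih$ for $i\ge1$. Substitute $y=P(s)$ and integrate by parts, using the antiderivatives of $\hat\rho$. Each step gains $1/b$. This proves (7.2).

Let $\eta$ be a Schwartz cutoff adapted to $B(z_0,1/b)$, with spectrum in $B(0,b)$, where $z_0=(x_0,t_0)$. It suffices to prove
$$b^n\|(\eta v)(\cdot,t_0)\|_2^2\lesssim b^{n+1}\|\eta v\|_2^2+\lambda^{-1}\mathcal Mf(z_0),$$
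since we can then convolve with $w_b$ in $x_0$. By the decay of the kernel and of $\eta$, we may assume that $|t_0|\lesssim1$ and that $f$ is supported in $B(x_0,C)$.

Split $v=v_1+v_2$, where $v_1$ comes from the set where $|m|>C_Nb^{-N}$. The contribution of $v_2$ to either side is $O(\lambda^Cb^{-2N}\|f\|_2^2)$, which is acceptable. By (7.2), each line $\{\xi=\bar\xi\}$ meets the spectrum of $\eta v_1$ in a set of measure $O(b)$. So the Cauchy–Schwarz inequality and Plancherel's theorem give $\|(\eta v_1)(\cdot,t_0)\|_2^2\lesssim b\|\eta v_1\|_2^2$. ∎

### The inductive step

Let $k\ge3$, and assume Proposition 7.1 for $k-1$. Consider a pure operator of type $k$, with $\lambda$ large.

*Layers.* Put
$$\psi_\delta=\prod_{j<k}\varphi\big(P^{(j)}(s)/(\lambda\delta^{k-j})\big).$$
Let $\delta_*$ be the dyadic number with $1\le\lambda\delta_*^k<2^k$. Insert into the integral for the multiplier the partition
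$$1=(1-\psi_{1/2})+\sum_{\delta_*<\delta\le1/2}(\psi_\delta-\psi_{\delta/2})+\psi_{\delta_*}.$$
The first term has type $k-1$, up to a negligible error. Call the output of each other term a *layer* $u^\delta$, and write $\Lambda=\lambda\delta^k$.

Split $u^\delta=\sum_{|\theta|=\delta}F_\theta$ by a smooth partition of unity in $s$. After dilation by $\lambda$, the $F_\theta$ satisfy (4.1). Define
$$\hat f_\theta=\varphi\big(P^{(k-1)}(s_\theta)/(C\lambda\delta)\big)\,a(\xi/\lambda)\hat f.$$
On the spectrum of $F_\theta$ we have $|\zeta|_\theta\sim\Lambda$. Rescaling gives
$$F_\theta\circ\mathcal L_\theta=\delta v_\theta,\qquad v_\theta=T^\theta_\Lambda(f_\theta\circ L_\theta).$$
Here $T^\theta_\Lambda$ has type $k-1$, uniformly in $\theta$ and $\delta$. The only exception is $\delta=\delta_*$. In that case $\Lambda\sim1$, and the bounds for $T^\theta_\Lambda$ used below are trivial.

For $\delta\le\ell\le1$ and $p\ge2$ we have
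$$\sum_\theta\|f_\theta\|_p^p+\sum_{|\tau|=\ell}\Big\|\mathrm{Av}_{X_\tau}\sum_{\theta\subset\tau}|f_\theta|^2\Big\|_q^q\lesssim\|f\|_p^p.\tag{7.3}$$
For $p=2$ this holds because the multipliers defining $f_\theta$ have bounded overlap, as $|P^{(k)}|\sim\lambda$. For $p=\infty$, the bound for $f_\theta$ is clear, and the bound for the average is (3.2) after dilation by $\lambda$. The hypothesis of (3.2) holds because $|\langle\gamma^{(k-1)}(s_\theta),v\rangle|\lesssim\ell^{1-k}\le\lambda\delta$ for $v\in X_\tau^*$. Interpolation gives the remaining $p$.

*The square function of a layer.* We claim that for all $4<p<\infty$,
$$\Big(\sum_{|\tau|=\ell}\|S_\tau\|_p^p\Big)^{1/p}\lesssim\ell^{\frac12-\frac2p}\,\delta^{\frac12+\frac2p}\,\Lambda^{-\sigma(p,k-1)}\,\Lambda^\varepsilon\|f\|_p.\tag{7.4}$$
We also claim that $\Lambda^\varepsilon$ may be replaced by $\delta^{-\varepsilon}$ if $p>4(k-1)$.

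Normalise $\|f\|_p=1$. Put $\Delta=(\ell/\delta)^{1-2/q}$ and
$$\|(H_\theta)\|_*=\Big(\sum_{|\tau|=\ell}\Big\|\sum_{\theta\subset\tau}H_\theta\circ\mathcal L_\theta^{-1}\Big\|_q^q\Big)^{1/q},\qquad Z(b)=\big\|(|v_\theta|^2*\omega_b)\big\|_*.$$
The square of the left side of (7.4) is $\lesssim\delta^2Z(\Lambda)$.

Apply Lemma 3.2 in each rescaled $\tau$, and use (7.3). Since $q>2$, the sum over scales is geometric, and we get $\|(\mathcal M(f_\theta\circ L_\theta))\|_*\lesssim\Delta$. So (7.1) gives, for $b\geq1$,
$$Z(b)\lesssim b^{n+1}\Lambda^{-2/(k-1)}\Delta.\tag{7.5}$$

By induction, $T_\Lambda^\theta$ has $L^p$ norm $O(\Lambda^{-\sigma'})$ with $\sigma'=\sigma(p,k-1)$. At $p=4(k-2)$ we use interpolation and take $\sigma'$ smaller by $\varepsilon$.

Let $M\ge1$ and $\Lambda^\varepsilon M\le b\le\Lambda$. Split $|v_\theta|^2*\omega_b$ into two parts with the multiplier $\varphi(M\xi/b)$. Apply Lemma 3.1, in each rescaled $\tau$, to the high part. The low part is dominated by $(|v_\theta|^2*_xw_{b/M})*\omega_b$, to which Lemma 7.3 applies. We obtain
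$$Z(b)\lesssim M^{1/q}\Lambda^{-2\sigma'}\Delta+Z(b/M).\tag{7.6}$$
Take $M=\Lambda^\varepsilon$, with $1/\varepsilon$ an integer. Iterate (7.6) from $b=\Lambda$ down to $b=\Lambda^\varepsilon$, and then use (7.5). Since $\sigma'\le1/(k-1)$, this proves (7.4).

Now let $p>4(k-1)$, so that $\sigma'=2/p$. Lemma 7.2 and the triangle inequality give
$$Z(b)\lesssim\delta^{-1}(b/\Lambda)^c\Lambda^{-4/p}.$$
If $\Lambda\le\delta^{-2/c}$, the second claim follows from the first. Otherwise iterate (7.6) with $M=\delta^{-\varepsilon/c}$, down to $b=\Lambda\delta^{1/c}\ge\Lambda^{1/2}$. This takes $1/\varepsilon$ steps, and at the end $Z(b)\lesssim\Lambda^{-4/p}$. The second claim follows.

*Conclusion.* Apply Proposition 4.2. Since $\nu<\frac12-\frac2p$, the sum over scales in $\mathcal N$ converges geometrically by (7.4).

If $4<p<4(k-1)$, then $\delta^{1/2+2/p}=(\Lambda/\lambda)^{\sigma(p,k)}$ and $\sigma(p,k-1)>\sigma(p,k)$. Hence
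$$\|u^\delta\|_p\lesssim\mathcal N\lesssim\lambda^{-\sigma(p,k)}\Lambda^{-c}\|f\|_p.\tag{7.7}$$
If $4(k-1)<p<4(k-1)+c_k$, then
$$\|u^\delta\|_p\lesssim\delta^{\frac12-\frac{2(k-1)}p-\varepsilon}\lambda^{-2/p}\|f\|_p.$$
Both bounds are summable over the layers. Larger $p$ follow by interpolation with $L^\infty$. This proves Proposition 7.1. ∎

## 8. Summing the frequencies

Let $\Pi_\mu$ be the Littlewood–Paley projection to $\{|\zeta|\sim\mu\}$ in $\mathbb R^{n+1}$.

**Lemma 8.1.** *Let $1<q<\infty$, and let $\mu_j\ge1$ be finitely many distinct dyadic numbers. Let $H_j,G_j\ge0$, with $\|H_j\|_q\le a_j$. Suppose that for dyadic $\mu\geq1$:*

*(a) $\|\Pi_\mu H_j\|_q\le(\mu_j/\mu)^ca_j$ if $\mu\ge\mu_j$;*

*(b) $\|(\omega_\mu*(H_j-G_j))_+\|_q\le(\mu/\mu_j)^ca_j$ if $\mu\le\mu_j$.*

*Then $\|\sum H_j\|_q\lesssim\|\sum G_j\|_q+(\sum a_j^q)^{1/q}$.*

*Proof.* For $\mu\le\mu_j$ let $E_{j,\mu}$ be the function in (b). For $\mu>\mu_j$ let $E_{j,\mu}(z)$ be the mean of $|H_j(z+h)-H_j(z)|$ over $|h|\le4/\mu$. With a smaller $c$,
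$$\|E_{j,\mu}\|_q\lesssim\min(\mu/\mu_j,\mu_j/\mu)^ca_j.$$

Put $H=\sum H_j$, and let $\mathsf M$ be the Hardy–Littlewood maximal operator. Consider a ball of radius $\sim1/\mu\le1$. For $\mu_j\geq\mu$, bound the oscillation of $H_j$ on it by the mean of $H_j$. On larger balls, bound the oscillation of $H$ by the mean of $H$. This gives, for the sharp maximal function,
$$H^\#\lesssim\mathsf M\Big(\sum G_j\Big)+\Big(\sum_\mu\Big(\sum_jE_{j,\mu}\Big)^q\Big)^{1/q}+\mathsf M(\omega*H).$$
The middle term is controlled by Young's inequality for sequences, and the last by (b) with $\mu=1$. The Fefferman–Stein inequality $\|H\|_q\lesssim\|H^\#\|_q$ completes the proof. ∎

**Proof of Theorem 1(b).** Let $\sigma=\sigma(p,n)$. Let $f_\lambda$ be slightly widened Littlewood–Paley pieces of $f$, so that $\sum\|f_\lambda\|_p^p\lesssim\|f\|_p^p$. Low frequencies are harmless. For outputs $u_\lambda$ with spatial frequency $\sim\lambda$, Littlewood–Paley theory reduces the problem to
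$$\Big\|\sum_\lambda\lambda^{2\sigma}|u_\lambda|^2\Big\|_q\lesssim\|f\|_p^2.\tag{8.1}$$

Suppose first that $p>4(n-1)$. Apply Lemma 8.1 with $H_\lambda=\lambda^{4/p}|T_\lambda f|^2$, $G_\lambda=0$ and $\mu_\lambda=\lambda$. Hypothesis (a) holds because $H_\lambda$ has spectrum in $\{|\zeta|\lesssim\lambda\}$. Hypothesis (b) is Lemma 7.2.

Now let $4<p<4(n-1)$, so that $n\ge3$. A fixed partition of unity reduces matters to pure operators. All pieces of type $n-1$ are summable by the triangle inequality, since $\sigma(p,n-1)>\sigma$. It remains to treat the layers with $k=n$.

Fix a dyadic $\Lambda$, and let $u_\lambda$ be the layer with $\lambda\delta^n=\Lambda$, when it exists. Let $S_\lambda$ be its square function. We prove (8.1) with an additional factor $\Lambda^{-c}$, which allows summation in $\Lambda$.

Apply Lemma 8.1 with $H_\lambda=\lambda^{2\sigma}|u_\lambda|^2$, $G_\lambda=C\lambda^{2\sigma}S_\lambda^2$ and $\mu_\lambda=\lambda$. Hypothesis (a) holds as before. In (4.2), only the terms with $\ell\lesssim\mu/\lambda$ survive convolution with $\omega_\mu$. By (7.7), hypothesis (b) therefore holds with $a_\lambda\sim\Lambda^{-c}\|f_\lambda\|_p^2$.

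It remains to bound $\|\sum\lambda^{2\sigma}S_\lambda^2\|_q$. We apply Lemma 8.1 again, now with $H_\lambda=\lambda^{2\sigma}S_\lambda^2$, $G_\lambda=0$ and $\mu_\lambda=1/\delta$. By (7.7), $\|H_\lambda\|_q\lesssim\Lambda^{-c}\|f_\lambda\|_p^2$. So it suffices to verify (a) and (b) with a loss $\Lambda^C$, and then to take a weighted geometric mean with this bound. Note that $\lambda^{2\sigma}\delta^{1+2/q}=\Lambda^{2\sigma}$.

For (b), the bound (7.1) gives $S_\lambda^2\lesssim\Lambda^C\delta^2W$, where $W$ is as in Lemma 3.2 with $g_\theta=|f_\theta|^2$. Only the terms $W_\ell$ with $\ell\gtrsim1/\mu$ survive convolution with $\omega_\mu$. By (7.3),
$$\|\omega_\mu*H_\lambda\|_q\lesssim\Lambda^C(\mu\delta)^{1-2/q}\|f_\lambda\|_p^2.$$

For (a), we may assume $\Lambda/\delta\ll\mu\lesssim\lambda$. Choose a dyadic $\ell\in[\delta,1]$ with $\ell\sim(\Lambda/(\mu\delta))^{1/n}$. On the spectrum of $|F_\theta|^2$ we have $|\zeta|_\theta\lesssim\Lambda$. So for $|\tau|=\ell$ and $s\in\tau$, the spectrum of $\Pi_\mu S_\tau^2$ satisfies
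$$|P(s)|\lesssim\ell^2\mu,\qquad|P'(s)|\lesssim\ell\mu.$$
With $q_1=n(n+1)$, Lemma 3.3(i) and (7.4) give
$$\|\Pi_\mu S_\lambda^2\|_{q_1}\lesssim\ell^{2/q_1-\varepsilon}\delta^{1+2/q_1}\|f_\lambda\|_{2q_1}^2.$$
By (7.4), the same bound without the power of $\ell$ holds at every exponent greater than $2$. Polarise the quadratic map $f\mapsto\Pi_\mu S_\lambda^2$ and use bilinear interpolation. Since $2<q<q_1$, this gives $\|\Pi_\mu H_\lambda\|_q\lesssim\Lambda^C\ell^c\|f_\lambda\|_p^2$, which is (a). ∎

**Proof of Theorem 2.** Take $\gamma$ to be a short arc of the unit circle, and choose $\mathcal O$ so that $\phi(\xi)=-|\xi|$ in §6. Finitely many such choices cover all directions. Put
$$v_\lambda=\rho(t)\lambda^{-1/2}e^{it\sqrt{-\Delta}}a(D/\lambda)g_\lambda.$$
Proposition 6.1 gives, for $p>4$,
$$\|v_\lambda\|_p+\lambda^{-1}\|\nabla_{x,t}v_\lambda\|_p\lesssim\lambda^{-2/p}\|g_\lambda\|_p.$$
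So $H_\lambda=\lambda^{4/p}|v_\lambda|^2$ satisfies hypothesis (a) of Lemma 8.1 with $\mu_\lambda=\lambda$.

The proof of Lemma 6.2, with $\tau=[0,1]$ and the factors $h_J$ omitted, gives $|v_\lambda|^2*\omega_\mu\lesssim(\mu/\lambda)\|g_\lambda\|_\infty^2$. By interpolation, (b) holds with $G_\lambda=0$. Apply Lemma 8.1 with $g_\lambda=\lambda^{1/2-2/p}f_\lambda$, and use Littlewood–Paley theory. ∎

## References

[BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

[BGHS] D. Beltran, S. Guo, J. Hickman, A. Seeger, *Sobolev improving for averages over curves in $\mathbb R^4$*, Adv. Math. 393 (2021).

[BH] D. Beltran, J. Hickman, *A counterexample for local smoothing for averages over curves*, arXiv:2505.07788.

[F] C. Fefferman, *The multiplier problem for the ball*, Ann. of Math. 94 (1971).

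[GGW] S. Gan, S. Guo, H. Wang, *A restricted projection problem for fractal sets in $\mathbb R^n$*, Camb. J. Math. 12 (2024).

[GM] L. Guth, D. Maldague, *A sharp square function estimate for the moment curve in $\mathbb R^n$*, arXiv:2309.13759.

[GMO] S. Gan, D. Maldague, C. Oh, *Sharp local smoothing estimates for curve averages*, arXiv:2507.09696.

[GOS] S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.

[GSW] L. Guth, N. Solomon, H. Wang, *Incidence estimates for well spaced tubes*, Geom. Funct. Anal. 29 (2019).

[GWZ] L. Guth, H. Wang, R. Zhang, *A sharp square function estimate for the cone in $\mathbb R^3$*, Ann. of Math. 192 (2020).

[HNS] Y. Heo, F. Nazarov, A. Seeger, *Radial Fourier multipliers in high dimensions*, Acta Math. 206 (2011).

[KLO] H. Ko, S. Lee, S. Oh, *Sharp smoothing properties of averages over curves*, Forum Math. Pi 11 (2023).

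[O] OpenAI, *Critical local smoothing for the three-dimensional wave equation*, preprint (2026), github.com/openai/math.

[PRS] M. Pramanik, K. Rogers, A. Seeger, *A Calderón–Zygmund estimate with applications to generalized Radon transforms and Fourier integral operators*, Studia Math. 202 (2011).

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[W] T. Wolff, *Recent work connected with the Kakeya problem*, in Prospects in Mathematics, Amer. Math. Soc., 1999.
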